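# The index of a $p$-adic differential equation with arbitrary exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that whenever the generalized index of a $p$-adic differential module exists, the module has finite irregularity and the index is given by Robba's formula. No hypothesis on exponents, radii of convergence, or Frobenius structures is needed. Consequently, the Grothendieck–Ogg–Shafarevich formula holds for every connection on a wide open curve, and for every overconvergent isocrystal on a curve, whose cohomology is finite-dimensional.

## Introduction

A differential equation on a $p$-adic disc or annulus may have infinite-dimensional cohomology. This already happens for $t\frac{d}{dt}-\lambda$ when $\lambda\in\mathbb Z_p$ is too well approximated by integers. When the cohomology is finite-dimensional, one wants to compute its Euler characteristic. Robba [Ro] reduced this to a local invariant at each end, the *generalized index*. For equations of order one, he showed that this invariant, whenever it exists, is determined by the slope of the generic radius of convergence. The corresponding problem in arbitrary order goes back to that paper.

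Young [Yo] treated equations with small radii. The essential difficulty lies at the other extreme, where all radii are maximal (the *Robba condition*) and the index is expected to vanish. To handle this case, Christol and Mebkhout [CM] created the theory of $p$-adic exponents, and proved the index formula when the exponents and their differences are not Liouville numbers. Their theory was simplified by Dwork [Dw] and refined by Kedlaya [K2].

The most general results known to us are those of Poineau and Pulita [PP5]. Assuming that the radii are log-affine at the boundary, they show that the cohomology is finite-dimensional exactly when the Robba part has finite generalized indices. Two gaps remain. Their index formulas take the vanishing of the contribution of the Robba part as an extra hypothesis. Also, they deduce finiteness of the irregularity from finiteness of cohomology only in the absence of Liouville numbers.

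In this paper we close both gaps. The results are as follows.

- If the generalized index of a differential module at an end of an annulus exists, then the irregularity there is finite and the index is its negative. In particular, the index is zero under the Robba condition. See Theorem 3.3.1.
- If a connection of rank $n$ on a wide open curve of genus $g$ with set of ends $Z$ has finite-dimensional de Rham cohomology, then its irregularities $s_z$ are finite and its Euler characteristic is $n(2-2g-\#Z)-\sum_z s_z$. See §4.1.
- The same formula holds for any overconvergent isocrystal on an affine curve with finite-dimensional rigid cohomology. See §4.2.
- Without finiteness, even the numerical consequences of the formula fail. We give an explicit equation whose convergence polygon is neither monotone nor subharmonic. See §4.3.

In the presence of Liouville numbers one cannot decompose a module according to its exponents, and we do not try to. We use only that a module of rank $n$ has $n$ exponents modulo $p^m$. By the pigeonhole principle, this leaves gaps in which a Laurent series can be cut off almost compatibly with the connection. A trace computation then approximates the index $p$-adically.

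The argument is a nonarchimedean relative of the vanishing of the index for quasidiagonal operators in the sense of Halmos [Ha]. Traces of commutators with a truncation are used as in Tate's theory of residues [Ta]. We do not address the question of *when* the cohomology is finite-dimensional, for instance for equations defined over $\overline{\mathbb Q}$.

## 1. Preliminaries

We first collect the functional analysis that we need.

**Notation 1.0.1.** Let $K$ be a complete nonarchimedean field of characteristic $0$ and residue characteristic $p>0$, with $|p|=p^{-1}$. Put $\omega=p^{-1/(p-1)}$ and $\theta=t\frac d{dt}$. For an interval $I$, let $A(I)$ be the ring of analytic functions on $|t|\in I$. A linear map $u$ *has an index* if its kernel and cokernel are finite-dimensional, and then $\operatorname{ind}u=\dim\ker u-\dim\operatorname{coker}u$. The letter $C$ denotes constants independent of the parameter $m$ introduced later.

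### 1.1. Operators on Laurent series

**Definition 1.1.1.** For $\sigma>0$, let $B_\sigma$ be the Banach space of series $\sum_{j\in\mathbb Z}x_jt^j$ with $x_j\in K^n$ and $|x_j|\sigma^j\to0$. Call the basis vectors $t^je_l$ *sites*, and call $j$ the *degree* of the site. Let $\pi^+$ and $\pi^-$ be the projectors onto degrees $\ge0$ and $<0$, and put $E_\sigma=\pi^+B_\sigma$.

We write operators as matrices $X=(X_{ij})$ of $n\times n$ blocks, and functionals as rows $\varphi=(\varphi_j)$. Their norms are
$$\|X\|_{\sigma\to\tau}=\sup_{i,j}|X_{ij}|\tau^i\sigma^{-j},\qquad \|\varphi\|_\sigma=\sup_j|\varphi_j|\sigma^{-j}.$$
Thus $\|\varphi\|_\sigma$ is nonincreasing in $\sigma$ if $\varphi=\varphi\pi^+$, and nondecreasing if $\varphi=\varphi\pi^-$. If $y$ is the projector onto a set of sites and $\sigma<\tau$, then
$$\begin{aligned}\|y\|_{\tau\to\sigma}&\le(\sigma/\tau)^N&&\text{if all their degrees are}\ge N,\\ \|y\|_{\sigma\to\tau}&\le(\tau/\sigma)^N&&\text{if all their degrees are}\le N.\end{aligned}\tag{1}$$

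A *compact* operator is a norm limit of operators of finite rank. We use the following facts from [Se]. A compact endomorphism $X$ has a trace, equal to the sum of its diagonal entries. It satisfies $|\operatorname{Tr}X|\le\|X\|$ and $\operatorname{Tr}XY=\operatorname{Tr}YX$ for bounded $Y$. The operator $1+X$ has index $0$.

**Definition 1.1.2.** For $J=[\gamma,\delta]$ with $0<\gamma<\delta$, let $\mathcal B_J$ be the Banach algebra of matrices defining bounded operators on both $B_\gamma$ and $B_\delta$. Its norm $\|\cdot\|_J$ is the larger of the two operator norms, so
$$|X_{ij}|\le\|X\|_J\min\{\gamma^{j-i},\delta^{j-i}\}.\tag{2}$$
This algebra acts on $B_\sigma$ for all $\sigma\in J$. It contains $\theta$ and the matrices over $A(J)$.

**Lemma 1.1.3.** *For $X\in\mathcal B_J$ and any $\sigma,\tau\in(\gamma,\delta)$, the matrices $\pi^+X\pi^-$ and $\pi^-X\pi^+$ define compact operators $B_\sigma\to B_\tau$.*

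*Proof.* By (2), $|X_{ij}|\tau^i\sigma^{-j}$ is at most $\|X\|_J(\tau/\delta)^i(\delta/\sigma)^j$, which tends to $0$ for $i\ge0>j$. It is also at most $\|X\|_J(\tau/\gamma)^i(\gamma/\sigma)^j$, which tends to $0$ for $i<0\le j$. ∎

### 1.2. Parametrices

**Lemma 1.2.1.** *Let $V,W$ be both Fréchet spaces, or both Hausdorff countable inductive limits of Banach spaces. Assume that continuous functionals separate the points of $V$. Let $u:V\to W$ be continuous and have an index.*

*(a) There are a continuous map $G:W\to V$ and continuous projectors $\kappa,F$, of ranks $\dim\ker u$ and $\dim\operatorname{coker}u$, such that $Gu=1-\kappa$ and $uG=1-F$.*

*(b) If $k:V\to W$ factors continuously through a compact operator between Banach spaces isomorphic to $c_0$, then $u+k$ has the same index as $u$.*

*Proof.* Choose a continuous projector $\kappa$ onto $\ker u$ and a complement $W_0$ of $uV$. The continuous bijection $\ker\kappa\oplus W_0\to W$ is open [Sch, §8]. This proves (a).

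For (b), write $k=yx$ with $x:V\to B$ and $y:B\to W$ such that $xGy$ is compact on $B$. Then $1+Gk$ and $1+kG$ have kernel and cokernel isomorphic to those of $1+xGy$. They therefore have index $0$, as do their finite rank perturbations $G(u+k)$ and $(u+k)G$. Hence $u+k$ has index $-\operatorname{ind}G=\operatorname{ind}u$. ∎

We call $(G,\kappa,F)$ a *parametrix* of $u$.

### 1.3. Winding numbers

**Definition 1.3.1.** For $U\in\mathcal B_J^\times$, put
$$w(U)=\operatorname{Tr}(\pi^--U\pi^-U^{-1})=\operatorname{Tr}([\pi^-,U]U^{-1}).$$
By Lemma 1.1.3 this is defined on $B_\sigma$ for $\sigma$ interior to $J$. Being a sum of diagonal entries, it depends neither on $\sigma$ nor on $J$. It is unchanged if $\pi^-$ is replaced by the projector onto degrees $\le N$, since the two differ by an operator of finite rank.

**Lemma 1.3.2.**

*(a) We have $w(UV)=w(U)+w(V)$.*

*(b) For $S\in\mathrm{GL}_n(A(J))$, $-w(S)$ is the slope of $\log|\det S|_\sigma$ with respect to $\log\sigma$.*

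*(c) For $Y\in\mathcal B_J$ and $a,b\ge0$, $\operatorname{Tr}([\pi^-,Y^a]Y^b)=0$. If $Y^a\to0$, then $w(1+Y)=0$.*

*(d) For $\sigma$ interior to $J$, the operator $\pi^+U\pi^+$ on $E_\sigma$ has index $w(U)$.*

*Proof.* Part (a) follows from invariance of the trace under conjugation. For (b), write $S=\sum S_jt^j$. Summing diagonal entries gives $w(S)=-\sum_j j\operatorname{tr}(S_j(S^{-1})_{-j})$. This is minus the constant term of $\theta(\det S)/\det S$.

For (c) we may assume $a>0$. By cyclicity, the trace equals $\frac a{a+b}\operatorname{Tr}[\pi^-,Y^{a+b}]$, and this commutator has zero diagonal. The second assertion follows by expanding $(1+Y)^{-1}$.

For (d), put $T=\pi^+U\pi^+$ and $P=\pi^+U^{-1}\pi^+$. Then $1-PT=\pi^+U^{-1}\pi^-U\pi^+$ and $1-TP=\pi^+U\pi^-U^{-1}\pi^+$ are compact, so $T$ has an index. The difference of their traces is $w(U)$. This difference does not change if $P$ is modified by a compact operator. We may thus replace $P$ by a parametrix $G$, which gives $\operatorname{Tr}\kappa-\operatorname{Tr}F=\operatorname{ind}T$. ∎

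## 2. Differential modules on annuli

We now treat separately the modules with no maximal radius and those satisfying the Robba condition.

**Hypothesis 2.0.1.** Throughout §2 and §3, let $I=(\alpha,\beta)$ with $0\le\alpha<\beta\le\infty$. Let $M$ be a free $A(I)$-module of rank $n$, with a fixed basis and a connection $\nabla$ for $d/dt$. Put $D=t\nabla$. Then $D\in\mathcal B_J$ for every closed $J\subset I$.

### 2.1. Radii of convergence

**Definition 2.1.1.** Let $r_1(\sigma)\le\dots\le r_n(\sigma)\le1$ be the intrinsic subsidiary radii of $M$ for the $\sigma$-Gauss norm [K1, §9.8]. Put $H_i=-\sum_{j\le i}\log r_j$ and $H=H_n$. Slopes, convexity and affinity always refer to the variable $\log\sigma$. The *Robba condition* means that $H=0$. The *irregularity at $\beta$* is the limit of the slopes of $H$ as $\sigma\to\beta$, possibly $+\infty$.

We use the following results from [K1].

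- **(R1)** Each $H_i$ is convex and piecewise affine, and $H$ has integer slopes (Theorem 11.3.2).
- **(R2)** Suppose that $H_i$ is affine and $r_i<r_{i+1}$ on an open interval. Over any relatively compact open subinterval, $M$ is then a direct sum whose first summand accounts for $r_1,\dots,r_i$ (Theorem 12.4.2).
- **(R3)** Under pushforward along $t\mapsto t^p$, a radius $r>\omega$ is replaced by $r^p$ and $p-1$ copies of $\omega^p$. A radius $r\le\omega$ is replaced by $p$ copies of $r/p$ (Theorem 10.5.1).
- **(R4)** Suppose that $r_n(\sigma)<\omega$ and that $v$ is a cyclic vector with $\nabla^nv=\sum_{i<n}a_i\nabla^iv$. Then the roots of $X^n-\sum a_iX^i$ have $\sigma$-norms $\omega/(\sigma r_j(\sigma))$ (Corollary 6.5.4).

**Lemma 2.1.2.** *Suppose that $H$ is affine on an open interval $I_0$, and let $J\subset I_0$ be closed. Over a neighborhood of $J$ we have $M=M'\oplus M''$, where all radii of $M'$ are less than $1$ and $M''$ satisfies the Robba condition.*

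*Proof.* We may assume $H\ne0$. Let $i$ be minimal such that $H_i=H$ on $I_0$. Then $-\log r_i=H-H_{i-1}$ is concave, nonnegative and not identically zero, so it is positive on $I_0$. Since $r_j=1$ for $j>i$, (R2) applies. ∎

The summands are free over closed subintervals, because $A(J)$ is a principal ideal domain.

### 2.2. Modules with no maximal radius

The next result is in substance due to Robba, Young, Christol–Mebkhout and Poineau–Pulita. We prove it in the form that we need.

**Lemma 2.2.1.** *Suppose that $r_n<1$ on $I$ and that $H$ is affine of slope $s$. For every closed $J\subset I$, we have $D\in\mathcal B_J^\times$ and $w(D)=-s$.*

*Proof.* We first show that every subinterval of $I$ contains a closed interval $J_1$ for which the claim holds.

Pushforward along $t\mapsto t^p$, with basis $t^ce_l$ for $0\le c<p$, only relabels the sites. It preserves $\pi^-$, replaces the norms by equivalent ones, and divides $D$ by $p$. By (R3), the new function $H$ takes the value $pH(\sigma)+np\log p$ at $\sigma^p$, so $s$ is unchanged. After finitely many such steps we may assume $r_n<\omega$ on a closed subinterval.

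Choose a cyclic vector over the fraction field. Shrink to an interval $J_1$ over which it gives a basis and $a_0$ is a unit. This change of basis conjugates $D$ in $\mathcal B_{J_1}$, and now $\nabla=\frac d{dt}+\Gamma$ with $\Gamma$ a companion matrix.

Fix $\sigma\in J_1$, and let $\mu>1/\sigma$ be the least norm of a root in (R4). Then $|a_i|_\sigma\le|a_0|_\sigma\mu^{-i}$ and $\mu^n\le|a_0|_\sigma$. If we give $\nabla^iv$ the norm $\mu^i$, it follows that $\Gamma^{-1}$ has norm at most $\mu^{-1}$. Hence $\Gamma^{-1}\frac d{dt}$ has norm less than $1$, and its powers tend to $0$ in $\mathcal B_{J_1}$.

Thus $\nabla$ is invertible, with $w(\nabla)=w(\Gamma)$. Since $|a_0|_\sigma=(\omega/\sigma)^ne^{H(\sigma)}$, Lemma 1.3.2 gives $w(\nabla)=n-s$. Therefore $w(D)=-s$.

Now let $J$ be arbitrary. Choose intervals $J_1,J_2$ as above on either side of $J$, and a relatively compact open interval containing all three. For $x\in M$, form the extension $M\oplus A(I)e$ with $De=x$. By (R2) it is, over that interval, a direct sum $N_1\oplus N_2$ in which $N_2$ has rank one and radius $1$.

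The map $M\to N_2$ vanishes because the radii are disjoint. So the extension splits, that is, $x=Dv$ for some $v$ analytic on the whole interval. Applying this to each site $x$, we see that the inverses of $D$ in $\mathcal B_{J_1}$ and $\mathcal B_{J_2}$ are the same matrix. This matrix then belongs to $\mathcal B_J$. ∎

### 2.3. The Robba condition

**Hypothesis 2.3.1.** Throughout §2.3, assume that $M$ satisfies the Robba condition, and fix a closed interval $J\subset I$.

Let $L_m$ be the Banach algebra of functions $\mathbb Z_p\to K$ that are given on each coset $c+p^m\mathbb Z_p$ by a convergent power series in $(x-c)/p^m$. Its norm is the maximum of the Gauss norms.

**Lemma 2.3.2.** *Evaluation of polynomials at $D$ extends to a homomorphism $L_m\to\mathcal B_J$, $f\mapsto f(D)$, of norm at most $Cp^{m(n-1)}$. If $f$ is invertible, then $w(f(D))=0$.*

*Proof.* The Dwork–Robba bound ([DR]; see [K1, Theorem 18.2.1]) says that the matrix of $t^i\nabla^i/i!=\binom Di$ on the basis has norm at most $C(1+i)^{n-1}$ at each endpoint of $J$. By the Leibniz rule, $\|\binom Di\|_J\le C(1+i)^{n-1}$.

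By Amice's theorem [Am], the polynomials $\lfloor i/p^m\rfloor!\binom xi$ form an orthonormal basis of $L_m$. The first assertion follows because $(1+h)^{n-1}|h!|$ is bounded in $h$.

The continuous bilinear form $(f,g)\mapsto\operatorname{Tr}([\pi^-,f(D)]g(D))$ vanishes on polynomials by Lemma 1.3.2(c), hence everywhere. This gives the second assertion. ∎

For a $p^m$-th root of unity $\zeta$, we obtain over $K(\zeta)$ the operator $\zeta^D=\sum_i(\zeta-1)^i\binom Di$. It commutes with $D$ and satisfies $\zeta^D(tv)=\zeta t\,\zeta^D(v)$.

The only input from the theory of exponents is their existence, which needs no condition on Liouville numbers. It is due to Christol–Mebkhout and Dwork, and we quote it in the form of [K2, Definition 3.4.11, Theorem 3.4.16(a)]; see also [K1, Theorem 13.5.5].

**Proposition 2.3.3.** *There exist $a_1,\dots,a_n\in\mathbb Z_p$ and $k>0$ with the following property. For every large $m$, there is a basis $v_1,\dots,v_n$ of $M$ over $A(J)$ such that $\zeta^Dv_l=\zeta^{a_l}v_l$ whenever $\zeta^{p^m}=1$. Its change-of-basis matrix $S_m$ satisfies $\|S_m^{\pm1}\|_J\le p^{km}$.*

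**Definition 2.3.4.** The *class* of the site $t^jv_l$ is $j+a_l\in\mathbb Z/p^m\mathbb Z$. We record three immediate properties.

- Among any $p^m$ consecutive degrees, there are exactly $n$ sites of each class.
- The matrix $S_m^{-1}DS_m$ has no nonzero entry between sites of different classes, because $D$ commutes with each $\zeta^D$.
- The projector onto class $0$ is $p^{-m}\sum_\zeta\zeta^D=\mathbf 1_{p^m\mathbb Z_p}(D)$.

## 3. The local index theorem

Put $E=A([0,\beta))^n=\bigcap_{\sigma<\beta}E_\sigma$ and $T=\pi^+D\pi^+$. Robba's *generalized index* of $D$ at $\beta$ is the index of $T$ on the Fréchet space $E$, when this exists. We first bound the slopes of $H$ in terms of the cokernel of $T$, and then compute the index.

**Notation 3.0.1.** Suppose that $H$ is affine of slope $s$ on a neighborhood of $J=[\gamma,\delta]$. Choose bases of the summands $M',M''$ of Lemma 2.1.2. We then have
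$$D=R(D'\oplus D'')R^{-1},\qquad R\in\mathrm{GL}_n(A(J)).$$
By Lemma 2.2.1, $D'$ is invertible and $w(D')=-s$. Apply Proposition 2.3.3 to $M''$, and put
$$X_m=R(1\oplus S_m),\qquad \widetilde D_m=S_m^{-1}D''S_m.$$
After enlarging $k$, the matrices $X_m^{\pm1}$ and $\widetilde D_m$ have norm at most $p^{km}$ in $\mathcal B_J$. Classes are assigned only to the sites of $M''$.

### 3.1. Finiteness of the irregularity

**Proposition 3.1.1.** *If $T$ has an index on $E$, and its cokernel has dimension $d$, then every slope of $H$ is at most $d+n$.*

*Proof.* Suppose that $H$ has a slope $s>d+n$, and use Notation 3.0.1. Fix $\gamma<\sigma<\rho<\delta$. Let $(G,\kappa,F)$ be a parametrix of $T$. By continuity, there is $\rho'\in(\delta,\beta)$ with $\|G\|_{\rho'\to\rho}<\infty$.

Let $y$ be the projector onto the sites of class $0$. Put $P=X_myX_m^{-1}$ and $U=D+P$. On $M''$, the operator $U$ is $f(D'')$ for $f(x)=x+\mathbf 1_{p^m\mathbb Z_p}(x)$. This function has an inverse in $L_m$ of norm at most $p^m$. By Lemmas 2.2.1 and 2.3.2,
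$$U\in\mathcal B_J^\times,\qquad\|U^{-1}\|_J\le Cp^{mn},\qquad w(U)=-s.$$
By Lemma 1.3.2(d), the bounded functionals $\varphi=\varphi\pi^+$ on $B_\sigma$ with $\varphi U\pi^+=0$ form a space of dimension at least $s$.

Write $y=y_-+y_0+y_+$ according as the degree is less than $-p^m/2$, lies in $[-p^m/2,p^m/2)$, or is at least $p^m/2$. The rank of $y_0$ is at most $n$. Since $s>d+n$, we can choose $\varphi\neq0$ as above which also satisfies $\varphi F=0$ and $\varphi X_my_0=0$.

By (1), we have $\|y_+\|_{\rho\to\sigma}\le(\sigma/\rho)^{p^m/2}$ and $\|y_-\|_{\rho\to\delta}\le(\rho/\delta)^{p^m/2}$. As $\|\varphi\|_\delta\le\|\varphi\|_\sigma$, this gives
$$\|\varphi P\|_\rho\le\varepsilon_m\|\varphi\|_\sigma,\qquad \varepsilon_m=p^{2km}\max\{\sigma/\rho,\rho/\delta\}^{p^m/2}.$$
Now $\varphi T=-\varphi P\pi^+$ and $\varphi=\varphi TG$, so
$$\|\varphi\|_{\rho'}\le C\varepsilon_m\|\varphi\|_\sigma.$$

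On the other hand, $\varphi=(\varphi D\pi^-+\varphi P\pi^-)U^{-1}$. Apply Lemma 1.1.3 to $D$ on an interval containing $\sigma$ and $\rho'$ in its interior. It gives $\|\varphi D\pi^-\|_\sigma\le C\|\varphi\|_{\rho'}$. Moreover $\|\varphi P\pi^-\|_\sigma\le\|\varphi P\|_\rho$. Combining these estimates, we obtain
$$\|\varphi\|_\sigma\le Cp^{mn}\varepsilon_m\|\varphi\|_\sigma.$$
This is impossible for large $m$. ∎

### 3.2. Cutoffs and traces

The following construction is the heart of the paper. The degree at which we cut is allowed to depend on the class.

**Lemma 3.2.1.** *In Notation 3.0.1, fix $\gamma<\rho<\rho'<\delta$. For large $m$ there exist $z_m^0,z_m^1\in\mathcal B_J$ with the following properties.*

*(a) For $\sigma<\tau$ in $J$, $\|z_m^i\|_{\tau\to\sigma}\to0$ as $m\to\infty$.*

*(b) Each $\|1-z_m^i\|_{\gamma\to\delta}$ is finite.*

*(c) We have $\|Dz_m^0-z_m^1D\|_{\rho\to\rho'}\to0$ as $m\to\infty$.*

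*(d) The operator $z_m^1-z_m^0$ is compact on $B_\rho$, with trace $-s$.*

*Proof.* Choose an integer $L\ge2$ such that
$$\eta=\max\{(\rho'/\delta)^L(\delta/\rho),\ (\gamma/\rho)^L(\rho'/\gamma)\}<1.$$
Take $m$ so large that $L^{n+1}m^2<p^m$. Each class $c$ then has at most $n$ sites with degree in $(m^2,L^{n+1}m^2]$. Hence there is $N_c\in\{m^2,Lm^2,\dots,L^nm^2\}$ such that no site of class $c$ has degree in $(N_c,LN_c]$.

On $M''$, let $y''$ be the projector onto the sites whose degree exceeds $N_c$, where $c$ is the class of the site. On $M'$, let $y'$ be the projector onto the degrees exceeding $m^2$. Put
$$z_m^0=X_m(y'\oplus y'')X_m^{-1},\qquad z_m^1=X_m(D'y'D'^{-1}\oplus y'')X_m^{-1}.$$

By (1), $\|z_m^i\|_{\tau\to\sigma}\le Cp^{2km}(\sigma/\tau)^{m^2}$, which proves (a). Part (b) also follows from (1), because $1-y'$ and $1-y''$ involve only degrees $\le L^nm^2$. The difference $z^1_m-z^0_m$ is conjugate to $(D'y'D'^{-1}-y')\oplus0$. This operator is compact with trace $w(D')=-s$, which proves (d).

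For (c), we have
$$Dz_m^0-z_m^1D=X_m\bigl(0\oplus[\widetilde D_m,y'']\bigr)X_m^{-1}.$$
A nonzero entry of the commutator joins two sites of the same class $c$, one of degree $\le N_c$ and the other of degree $>LN_c$. Let $i$ be the degree of its row and $j$ that of its column. By (2), its absolute value multiplied by $\rho'^i\rho^{-j}$ is at most
$$p^{km}(\rho'/\delta)^i(\delta/\rho)^j\quad\text{if } i>LN_c,\ j\le N_c,$$
$$p^{km}(\rho'/\gamma)^i(\gamma/\rho)^j\quad\text{if } i\le N_c,\ j>LN_c.$$
Both bounds are at most $p^{km}\eta^{N_c}$. The norm in (c) is therefore at most $p^{3km}\eta^{m^2}$, which tends to $0$. ∎

**Proposition 3.2.2.** *Suppose that $H$ is affine of slope $s$ on a neighborhood of $[\rho,\rho']$, where $\rho<\rho'$. Let $G:E_{\rho'}\to E_\rho$ be bounded, and let $\kappa,F:E_\rho\to E_{\rho'}$ be bounded of finite rank. Assume that $GT=1-\kappa$ and $TG=1-F$ as maps $E_{\rho'}\to E_\rho$. Then*
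$$\operatorname{Tr}\kappa-\operatorname{Tr}F=-s.$$

*Proof.* Choose $J$ as in Notation 3.0.1 with $[\rho,\rho']$ in its interior. Apply Lemma 3.2.1, and put $Q^i=\pi^+(1-z_m^i)\pi^+$. By property (b), the entries of $Q^i$ satisfy
$$|(Q^i)_{ab}|\,\rho'^a\rho^{-b}\le\|1-z^i_m\|_{\gamma\to\delta}\,(\rho'/\delta)^a(\gamma/\rho)^b.$$
Hence $Q^i:E_\rho\to E_{\rho'}$ is compact. Taking traces on $E_{\rho'}$ and using cyclicity, we obtain
$$\operatorname{Tr}(Q^0\kappa)-\operatorname{Tr}(Q^1F)=\operatorname{Tr}Q^0-\operatorname{Tr}Q^1+\operatorname{Tr}\bigl((Q^1T-TQ^0)G\bigr).\tag{3}$$
We let $m\to\infty$ in each term.

By property (a), $\|1-Q^i\|_{\rho'\to\rho}\to0$ on $E_{\rho'}$. Since $\kappa$ and $F$ have finite rank, the left side of (3) tends to $\operatorname{Tr}\kappa-\operatorname{Tr}F$.

Next, $\operatorname{Tr}Q^0-\operatorname{Tr}Q^1$ is the sum of the diagonal entries of $z^1_m-z^0_m$ in nonnegative degrees. The diagonal entries of $z_m^i$ in negative degrees are bounded by $\|z^i_m\|_{\delta\to\gamma}$, which tends to $0$. By property (d), $\operatorname{Tr}Q^0-\operatorname{Tr}Q^1\to-s$.

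Finally, we have
$$Q^1T-TQ^0=\pi^+(Dz_m^0-z_m^1D)\pi^+-(\pi^+D\pi^-)z_m^0\pi^++\pi^+z_m^1(\pi^-D\pi^+).$$
In the norm $\|\cdot\|_{\rho\to\rho'}$, the first term tends to $0$ by property (c). The other two are bounded by
$$\|\pi^+D\pi^-\|_{\gamma\to\rho'}\|z_m^0\|_{\rho\to\gamma}\qquad\text{and}\qquad\|z_m^1\|_{\delta\to\rho'}\|\pi^-D\pi^+\|_{\rho\to\delta}.$$
These tend to $0$ by property (a) and Lemma 1.1.3, applied to $D$ on a larger interval. The trace of a compact operator is bounded by its norm, so the last term of (3) tends to $0$. ∎

### 3.3. The index formula

**Theorem 3.3.1.** *Suppose that the generalized index of $D$ at $\beta$ exists. Then $H$ is affine near $\beta$, say of slope $s$, and the generalized index equals $-s$. In particular, it equals $0$ if $M$ satisfies the Robba condition.*

*Proof.* The slopes of $H$ are nondecreasing integers by (R1), and they are bounded by Proposition 3.1.1. Hence $H$ is affine on some interval $(\alpha',\beta)$.

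Let $(G,\kappa,F)$ be a parametrix of $T$ on $E$. For some $\rho\in(\alpha',\beta)$, the finite rank operators $\kappa$ and $F$ extend continuously to $E_\rho$. For some $\rho'\in(\rho,\beta)$, the map $G$ extends to a bounded map $E_{\rho'}\to E_\rho$. The parametrix identities persist by density.

Proposition 3.2.2 now gives $\dim\ker T-\dim\operatorname{coker}T=-s$ in $K$. Since $K$ has characteristic $0$, this is an equality of integers. ∎

## 4. Curves

We pass from the local theorem to global formulas by the usual gluing argument, as in [Ro], [CM] and [PP5].

### 4.1. Wide open curves

**Hypothesis 4.1.1.** Let $\overline X$ be a smooth, projective, geometrically connected curve of genus $g$ over $K$, and let $Z\subset\overline X(K)$ be finite and nonempty. Choose pairwise disjoint open discs $\Delta_z$ around the points $z\in Z$. Choose coordinates $t_z$ identifying $\Delta_z$ with $\alpha_z<|t_z|\le\infty$, with $z$ at infinity. For some $\beta_z\in(\alpha_z,\infty]$, let $X$ be the complement in $\overline X^{\rm an}$ of the sets $|t_z|\ge\beta_z$.

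This includes open discs, open annuli, and analytifications of affine curves with rational points at infinity. The space $X$ is quasi-Stein, so de Rham cohomology is computed by global sections.

**Theorem 4.1.2.** *Let $M$ be a vector bundle of rank $n$ with connection on $X$, such that $H^1_{\rm dR}(X,M)$ is finite-dimensional. Then the irregularity $s_z$ of $M$ at each $\beta_z$ is finite, and*
$$\dim H^0_{\rm dR}(X,M)-\dim H^1_{\rm dR}(X,M)=n(2-2g-\#Z)-\sum_{z\in Z}s_z.$$

*Proof.* The map $\nabla:M(X)\to(M\otimes\Omega)(X)$ has an index, hence a parametrix. These Fréchet spaces are inverse limits, with dense transition maps, of spaces of sections over affinoids. So the parametrix survives any completed extension of scalars. The dimensions of cohomology are therefore unchanged by such an extension, as are the radii. We may thus assume that $K$ is spherically complete. Then $M$ is free on each annulus $X\cap\Delta_z$ by [La].

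Fix bases on these annuli, and let $E_z,T_z$ be as in §3. Restricting and applying $\pi^+$ defines maps
$$r^0:M(X)\to\bigoplus_zE_z,\qquad r^1:(M\otimes\Omega)(X)\to\bigoplus_zE_z,$$
where forms are written as multiples of $dt_z/t_z$.

Glue $M$ with the bundles $t_z^{-1}\mathcal O^n$ on the $\Delta_z$, obtaining a bundle $\overline M$ on $\overline X$. By the Mayer–Vietoris sequence, the kernel and cokernel of $r^0$ are $H^0(\overline M)$ and $H^1(\overline M)$. The same holds for $r^1$ with $\overline M\otimes\Omega(Z)$ in place of $\overline M$. By Riemann–Roch,
$$\operatorname{ind}r^1-\operatorname{ind}r^0=n(2g-2+\#Z).$$

Put $T=\bigoplus_zT_z$. At each end, $r^1\nabla-Tr^0$ is restriction followed by $\pi^+D\pi^-$. This map factors through the compact inclusion $\pi^-B_{\sigma'}\to\pi^-B_\sigma$ for any $\alpha_z<\sigma'<\sigma<\beta_z$. Indeed, $\pi^+D\pi^-$ maps $\pi^-B_\sigma$ continuously into $E_z$ by Lemma 1.1.3.

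By Lemma 1.2.1(b), $Tr^0$ has the same index as $r^1\nabla$. Hence each $T_z$ has an index, and
$$\operatorname{ind}\nabla=\sum_z\operatorname{ind}T_z-n(2g-2+\#Z).$$
We conclude by Theorem 3.3.1. ∎

For an open disc, the theorem says that the index is $n-s$ whenever it exists.

### 4.2. Overconvergent isocrystals

**Theorem 4.2.1.** *Assume that $K$ is discretely valued. Let $U$ be the complement of a finite nonempty set $Z$ of rational points in a smooth, projective, geometrically connected curve of genus $g$ over the residue field. Let $M$ be an overconvergent isocrystal of rank $n$ on $U$ such that $H^1_{\rm rig}(U,M)$ is finite-dimensional. Then*
$$\dim H^0_{\rm rig}(U,M)-\dim H^1_{\rm rig}(U,M)=n(2-2g-\#Z)-\sum_{z\in Z}\operatorname{Irr}_z(M).$$

*Proof.* Lift the projective curve to a smooth curve over the valuation ring. Take the $\Delta_z$ to be the residue discs of $Z$, with $\alpha_z=1$. Rigid cohomology is computed by the direct limit of the de Rham complexes of §4.1 as all $\beta_z$ decrease to $1$.

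At each $z$, overconvergence gives $H(\sigma)\to0$ as $\sigma\to1$. Hence $H$ is affine on some interval $(1,\beta)$ [K1, Lemma 12.6.2]. Its slope there is, by definition, the Christol–Mebkhout irregularity $\operatorname{Irr}_z(M)$.

Now repeat the gluing argument for Theorem 4.1.2, with $E_z$ replaced by $E^\dagger=\bigcup_{\sigma>1}E_\sigma$. All the spaces are Hausdorff countable inductive limits of Banach spaces, so Lemma 1.2.1 still applies. We find that each $T_z$ has an index on $E^\dagger$, and that it suffices to show that this index is $-\operatorname{Irr}_z(M)$.

Let $(G,\kappa,F)$ be a parametrix of $T_z$. Choose $\rho'\in(1,\beta)$ such that $E_{\rho'}$ contains the images of $\kappa$ and $F$. The continuous map $G:E_{\rho'}\to E^\dagger$ factors continuously through $E_\rho$ for some $\rho\in(1,\rho')$ [Sch, §8]. Proposition 3.2.2 gives the required value. ∎

### 4.3. An example with infinite-dimensional cohomology

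On a disc, Theorem 4.1.2 implies $n-s\le\dim H^0$. This inequality expresses the monotonicity of the total height of the convergence polygon. Kedlaya [K3, §6] proves monotonicity in residue characteristic $0$, and expresses the hope that it holds for $p>0$. Poineau and Pulita [PP3] pointed out a link between subharmonicity, the index formula and Liouville numbers. The following explicit example shows that the finiteness hypothesis cannot be dropped.

**Example 4.3.1.** Fix an irrational $\epsilon\in(0,1)$. Starting from a large integer $n_1$, put $n_{i+1}=n_i+p^{\lfloor\epsilon n_i\rfloor}$, and let $\lambda\in\mathbb Z_p$ be the limit. Then $|\lambda-n_i|=p^{-\lfloor\epsilon n_i\rfloor}$, while $|\lambda-j|\ge1/j$ for $n_i<j<n_{i+1}$. Hence $\liminf_j|\lambda-j|^{1/j}=p^{-\epsilon}$, and in particular $\lambda\notin\mathbb Z$.

Write $\partial=d/dt$, and take $c=p^h$ with $h$ large. Over $\mathbb C_p$, consider the equation
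$$(\partial-c)\mathcal Ly=0,\qquad \mathcal L=\partial^2-t\partial+\lambda.$$

The recursion $u=(\lambda+u'+u^2)/t$ has a solution $u\in\lambda t^{-1}+t^{-3}\mathbb Z_p[[t^{-1}]]$, and $\mathcal L=(\partial-t+u)(\partial-u)$. There is $\sigma_0>1$, independent of $h$, such that $\exp\int(u-\lambda/t)\,dt$ is an analytic unit on $|t|>\sigma_0$. There the factor $\partial-u$ is equivalent to $\partial-\lambda/t$.

Put $\sigma_1=\omega/|c|$. For $\sigma_0<\sigma<\sigma_1$, the three first-order factors show that the intrinsic radii are $\omega/\sigma^2,1,1$. So $s=2$ and $n-s=1$. The factorization also shows that $\mathcal L$ kills no nonzero analytic function on a disc of radius greater than $\sigma_0$ about $0$. Indeed, $\partial-t+u$ has radius less than $1$, and $\lambda\notin\mathbb Z$.

The Hermite polynomials $\mathrm{He}_j$ are monic with integer coefficients. They therefore form an orthogonal basis of the functions on any closed disc of radius at least $1$ about $0$. They satisfy
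$$\mathcal L\,\mathrm{He}_j=(\lambda-j)\mathrm{He}_j,\qquad e^{ct-c^2/2}=\sum_j\frac{c^j}{j!}\mathrm{He}_j.$$
Up to a scalar, the only possible solution on a disc of radius greater than $\sigma_0$ is thus
$$y=\sum_j\frac{c^j}{j!\,(\lambda-j)}\mathrm{He}_j.$$
Its radius of convergence is $r=p^{-\epsilon}\sigma_1$, which exceeds $\sigma_0$ for large $h$. On any open disc about $0$ with radius in $(r,\sigma_1)$, we therefore have $n-s=1$ but $H^0=0$.

For $\sigma_0<\sigma<\sigma_1$, the radii of optimal convergence [K2, §4.3] at the $\sigma$-Gauss point are $\omega/\sigma$, $\sigma$ and $\max\{\sigma,r\}$. The total height of the convergence polygon is accordingly
$$-\log\omega-\log\max\{\sigma,r\}.$$
For $\sigma>r$ it increases toward the center, so it is not monotone in the sense of [K3]. Since $\log_pr$ is irrational, the $r$-Gauss point is of type 3 and has only two branches. The total height has Laplacian $-1$ there, so it is not subharmonic.

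## References

[Am] Y. Amice, *Interpolation $p$-adique*, Bull. Soc. Math. France 92 (1964).

[CM] G. Christol and Z. Mebkhout, *Sur le théorème de l'indice des équations différentielles $p$-adiques*. I, Ann. Inst. Fourier 43 (1993); II, Ann. of Math. 146 (1997); III, Ann. of Math. 151 (2000); IV, Invent. Math. 143 (2001).

[Dw] B. Dwork, *On exponents of $p$-adic differential modules*, J. Reine Angew. Math. 484 (1997).

[DR] B. Dwork and P. Robba, *Effective $p$-adic bounds for solutions of homogeneous linear differential equations*, Trans. Amer. Math. Soc. 259 (1980).

[Ha] P. R. Halmos, *Ten problems in Hilbert space*, Bull. Amer. Math. Soc. 76 (1970).

[K1] K. S. Kedlaya, *$p$-adic Differential Equations*, Cambridge University Press, 2010.

[K2] K. S. Kedlaya, *Local and global structure of connections on nonarchimedean curves*, Compos. Math. 151 (2015); corrigendum (with A. Shiho), Compos. Math. 153 (2017).

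[K3] K. S. Kedlaya, *Convergence polygons for connections on nonarchimedean curves*, arXiv:1505.01890.

[La] M. Lazard, *Les zéros d'une fonction analytique d'une variable sur un corps valué complet*, Publ. Math. IHÉS 14 (1962).

[PP3] J. Poineau and A. Pulita, *The convergence Newton polygon of a $p$-adic differential equation III: global decompositions*, arXiv:1308.0859.

[PP5] J. Poineau and A. Pulita, *The convergence Newton polygon of a $p$-adic differential equation V: local index theorems*, arXiv:1309.3940.

[Ro] P. Robba, *Indice d'un opérateur différentiel $p$-adique IV. Cas des systèmes. Mesure de l'irrégularité dans un disque*, Ann. Inst. Fourier 35 (1985).

[Sch] P. Schneider, *Nonarchimedean Functional Analysis*, Springer, 2002.

[Se] J.-P. Serre, *Endomorphismes complètement continus des espaces de Banach $p$-adiques*, Publ. Math. IHÉS 12 (1962).

[Ta] J. Tate, *Residues of differentials on curves*, Ann. Sci. École Norm. Sup. (4) 1 (1968).

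[Yo] P. T. Young, *Radii of convergence and index for $p$-adic differential operators*, Trans. Amer. Math. Soc. 333 (1992).
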